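\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Proj}{\mathscr P}
\newcommand{\Mon}{\mathscr M}
\newcommand{\aA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\cC}{\mathbb C}
\newcommand{\oO}{\mathbb O}
\newcommand{\xX}{\mathbb X}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zt}{\mathbb Z_3}
\newcommand{\Sum}{\mathsf{Sum}}
\newcommand{\Diff}{\mathsf{Diff}}
\newcommand{\Edge}{\mathsf{Edge}}
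\newcommand{\Apart}{\mathsf{Apart}}
\newcommand{\Zero}{\mathsf{Zero}}
\newcommand{\etalchar}[1]{$^{#1}$}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Topology is irrelevant after all]{Topology is irrelevant after all\\
(for height 1 identities over finitely homogeneous structures)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dichotomy conjecture for Constraint Satisfaction Problems (CSPs) of reducts of finitely bounded homogeneous structures predicts that a template is tractable unless its polymorphism clone has a uniformly continuous minion homomorphism to the projections. Bodirsky, Mottet, Ol\v{s}\'ak, Opr\v{s}al, Pinsker, and Willard showed that no single height~1 condition describes this borderline, and that uniform continuity cannot be dropped for general $\omega$-categorical structures. They left open whether it can be dropped within the range of the conjecture.

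We prove that it can. For every $k\geq 3$ we give an explicit non-trivial height~1 condition $\Lambda_k$ with the following property. If $\bB$ is a reduct of a homogeneous structure with finitely many relations, all of arity less than $k$, then $\Pol(\bB)$ either satisfies $\Lambda_k$ or has a uniformly continuous minion homomorphism to the projections. Neither finite boundedness nor a Ramsey expansion is needed.

The bound on the arity is optimal for every $k$. Moreover, the projections cannot be replaced by an arbitrary clone on a finite set, even for $\bB=(\Q,<)$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{constraint satisfaction problem} $\CSP(\bB)$ of a structure $\bB$ with finitely many relations asks whether a given finite structure has a homomorphism to $\bB$. Graph 3-coloring is the CSP of the triangle, and testing a digraph for acyclicity is the CSP of $(\Q,<)$. The second example is one of many natural problems for which the \emph{template} $\bB$ has to be infinite.

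For finite templates, the complexity of the CSP can be read off from the clone $\Pol(\bB)$ of polymorphisms of $\bB$. All that matters is which \emph{height~1 identities}, that is, identities without nested function symbols, hold in this clone. Let $\Proj$ be the clone of projections on $\{0,1\}$; the remaining notions are defined in Section~\ref{sec:prelims}.

\begin{theorem}[\cite{Bul17,Zhu20}, with \cite{Sig10,BOP18}]\label{thm:finite}
Let $\bB$ be finite. If $\Pol(\bB)$ has a minion homomorphism to $\Proj$, then $\CSP(\bB)$ is \textsf{NP}-complete. Otherwise, some $s\in\Pol(\bB)$ satisfies the Siggers identity
\[
  s(x,y,x,z,y,z)\approx s(y,x,z,x,z,y),
\]
and $\CSP(\bB)$ is in \textsf{P}.
\end{theorem}

Bodirsky and Pinsker conjectured that the dichotomy extends to first-order reducts of finitely bounded homogeneous structures (see \cite{BPP21}). By \cite{BOP18,BKOPP19}, their conjecture can be put as follows.

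\begin{conjecture}\label{conj:main}
Let $\bB$ be a first-order reduct, with finite signature, of a finitely bounded homogeneous structure. If $\Pol(\bB)$ has no uniformly continuous minion homomorphism to $\Proj$, then $\CSP(\bB)$ is in \textsf{P}.
\end{conjecture}

When such a homomorphism exists, $\CSP(\bB)$ is \textsf{NP}-complete \cite{BOP18}. The hypothesis of the conjecture is only local. It says that on each finite subset of $\bB$ some non-trivial height~1 condition holds, and the condition may change with the subset. A comparison with Theorem~\ref{thm:finite} leads to two questions, which go back to \cite{BOP18,BP20} and are the subject of \cite{BMOOPW19}.
\begin{enumerate}
\item Is Conjecture~\ref{conj:main} unchanged if the words ``uniformly continuous'' are deleted?
\item Is its hypothesis equivalent to one fixed height~1 condition?
\end{enumerate}

Bodirsky, Mottet, Ol\v{s}\'ak, Opr\v{s}al, Pinsker, and Willard \cite{BMOOPW19,BMOOPW21} answered Question~(2) negatively: each non-trivial height~1 condition fails for some tractable template in the range of the conjecture. They also built an $\omega$-categorical structure with slow orbit growth whose polymorphism clone has a minion homomorphism to $\Proj$, but no uniformly continuous one. Gillibert, Jonu\v{s}as, Kompatscher, Mottet, and Pinsker \cite{GJKMP22} later found such a structure with a finite signature. Both examples lie outside the range of the conjecture, so they do not decide Question~(1).

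Positive answers were known in special cases. These include the reducts of $(\mathbb N,=)$, of $(\Q,<)$, of the random graph, and of the random partial order \cite{BKOPP19}. Furthermore, homogeneous structures of bounded arity which embed their own square satisfy non-trivial height~1 conditions that depend only on the arity \cite{GJKMP22}. Very recently, Karl and Pinsker \cite{KP26} proved that for reducts of homogeneous Ramsey structures with finite signature, every \emph{clone} homomorphism to $\Proj$ is uniformly continuous. Their argument uses that clone homomorphisms respect composition with unary operations, which minion homomorphisms need not do.

\subsection*{Contributions}

We answer Question~(1) positively on the whole range of the conjecture, and beyond it. We also show that Question~(2) has a positive answer as soon as the arity of the underlying homogeneous structure is bounded. For each $k\geq3$, Definition~\ref{def:lambda} gives a non-trivial height~1 condition $\Lambda_k$, which consists of $2k+2$ identities in three variables.

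\begin{theorem}\label{thm:main}
Let $k\geq 3$, and let $\aA$ be a homogeneous structure with finitely many relations, all of arity less than $k$. Let $\bB$ be a first-order reduct of $\aA$, or more generally a structure first-order interpretable in $\aA$. The following are equivalent.
\begin{enumerate}
\item $\Pol(\bB)$ has no uniformly continuous minion homomorphism to $\Proj$.
\item $\Pol(\bB)$ has no minion homomorphism to $\Proj$.
\item $\Pol(\bB)$ satisfies $\Lambda_k$.
\item The model-complete core of $\bB$ has a pseudo-Siggers polymorphism.
\end{enumerate}
\end{theorem}

The structure $\aA$ need not be finitely bounded or have a Ramsey expansion, and the signature of $\bB$ may be infinite. The equivalence of (1) and (4) is known from \cite{BP20,BKOPP19}; what is new is that they imply (2) and (3). We do not prove Conjecture~\ref{conj:main} itself, but the theorem reduces it to the statement that $\CSP(\bB)$ is in \textsf{P} whenever $\Pol(\bB)$ satisfies some $\Lambda_k$. For reducts of binary homogeneous structures, the single condition $\Lambda_3$ draws the conjectured borderline.

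In particular, the negative answer to Question~(2) in \cite{BMOOPW19} necessarily uses homogeneous structures of unbounded arity. Our second result locates the exact arity at which $\Lambda_k$ stops working.

\begin{theorem}\label{thm:sharp}
For every $k\geq3$ there is a reduct $\bB_k$ of a finitely bounded homogeneous structure with relations of arity at most $k$ such that
\begin{itemize}
\item $\Pol(\bB_k)$ satisfies $\Lambda_{k+1}$ but not $\Lambda_k$;
\item $\CSP(\bB_k)$ is first-order definable, and hence in \textsf{P}.
\end{itemize}
The conditions $\Lambda_3,\Lambda_4,\dots$ form a strictly decreasing chain.
\end{theorem}

Finally, Theorem~\ref{thm:main} depends on the target being $\Proj$. For other clones on a finite set, topology is relevant even within the range of the conjecture.

\begin{theorem}\label{thm:rationals}
Let $\Mon:=\Pol(\{0,1\},\leq,\{0\},\{1\})$. There is a minion homomorphism from $\Pol(\Q,<)$ to $\Mon$, but no uniformly continuous one.
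\end{theorem}

The proof of Theorem~\ref{thm:main} starts from the pseudo-Siggers operation provided by Barto and Pinsker \cite{BP20}. We compose it with itself many times and take the minors given by linear forms over $\Zt$. If $\Lambda_k$ fails, then a single invariant relation recognizes which $k$-tuples of these forms sum to zero. The Hales--Jewett theorem shows that this is impossible in a homogeneous structure of arity less than $k$.

Two ideas here come from earlier work. Using composition to turn a pseudo-identity into a large configuration that the template cannot accommodate is the strategy of \cite{BKOPP19}, where the obstruction is orbit growth. The Ramsey-theoretic step is essentially Macpherson's argument that homogeneous structures with finite relational signature interpret no infinite group \cite{Mac91}. Walsberg \cite{Wal26} pointed out that this argument also excludes much weaker encodings of vector spaces, of the kind we need.

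\section{Notation and definitions}\label{sec:prelims}

All structures are relational and countable, possibly finite. The domains of $\aA,\bB,\cC$ are $A,B,C$. Maps are applied to tuples entrywise. For model-theoretic background, see \cite{Hod97}.

\subsection{Polymorphisms and height 1 conditions}

We index the arguments of an operation by an arbitrary finite non-empty set $I$, and call $f\colon B^I\to B$ an \emph{$I$-ary operation}. It is a \emph{polymorphism} of $\bB$ if it is a homomorphism from the power $\bB^I$ to $\bB$. The set $\Pol(\bB)$ of all polymorphisms is a \emph{clone}: it contains the projections $\pr_i\colon x\mapsto x(i)$ and is closed under composition.

For $\pi\colon I\to J$, the \emph{minor} $f^\pi$ is the $J$-ary operation $f^\pi(x):=f(x\circ\pi)$. We have
\[
  (f^\pi)^\rho=f^{\rho\circ\pi}\qquad\text{and}\qquad (\pr_i)^\pi=\pr_{\pi(i)}.
\]
A \emph{height~1 condition} is a finite set $\Sigma$ of formal identities $f^\pi\approx g^\rho$, where $f$ and $g$ are function symbols and $\pi$ and $\rho$ have a common codomain. A clone on $B$ \emph{satisfies $\Sigma$ on} $F\subseteq B$ if the symbols can be assigned members of the clone so that the two sides of each identity agree on all arguments from $F$. It \emph{satisfies} $\Sigma$ if it does so on $B$. The condition is \emph{trivial} if $\Proj$ satisfies it. It \emph{implies} $\Sigma'$ if all clones that satisfy $\Sigma$ satisfy $\Sigma'$.

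\subsection{Minion homomorphisms}

An arity-preserving map $\xi$ between clones is a \emph{minion homomorphism} if $\xi(f^\pi)=\xi(f)^\pi$ for all $f$ and $\pi$. Such a map sends solutions of a height~1 condition to solutions. Hence a clone that satisfies a non-trivial condition has no minion homomorphism to $\Proj$. A minion homomorphism $\xi$ from a clone on $B$ to a clone on a finite set is \emph{uniformly continuous} if for every $I$ there is a finite $F\subseteq B$ such that, for $I$-ary $f$, the value $\xi(f)$ depends only on the restriction of $f$ to $F^I$.

Suppose that $\bB$ and $\cC$ are \emph{homomorphically equivalent}, i.e., there are homomorphisms $g\colon\cC\to\bB$ and $h\colon\bB\to\cC$. Sending $f$ to the operation $x\mapsto h(f(g\circ x))$ is a minion homomorphism $\Pol(\bB)\to\Pol(\cC)$, and there is a similar one in the other direction. So the two clones satisfy the same height~1 conditions. Composing with these maps also shows that if one of the clones has a uniformly continuous minion homomorphism to $\Proj$, then both do.

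\subsection{Logic and model theory}

A structure $\bB$ is \emph{$\omega$-categorical} if its automorphism group $\Aut(\bB)$ has finitely many orbits on $B^n$ for each $n$. It is \emph{homogeneous} if tuples that satisfy the same atomic formulas, equalities included, lie in the same orbit. Homogeneous structures with finite signature are $\omega$-categorical. A structure with finite signature is \emph{finitely bounded} if the finite structures that embed into it are precisely the finite models of some universal sentence.

We say that $\bB$ is \emph{first-order interpretable} in $\aA$ if there are a definable set $D\subseteq A^m$ and a surjection $\theta\colon D\to B$ under which equality and all relations of $\bB$ have definable preimages. Definitions are without parameters. \emph{First-order reducts} are the case where $D=A$ and $\theta=\id$. Every $\alpha\in\Aut(\aA)$ preserves $D$ and induces an automorphism $\alpha'$ of $\bB$ with $\theta(\alpha(a))=\alpha'(\theta(a))$ for $a\in D$. In particular, $\bB$ is $\omega$-categorical if $\aA$ is.

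The following compactness principle is standard.

\begin{lemma}\label{lem:compact}
Let $\bB$ be $\omega$-categorical. If $\Pol(\bB)$ satisfies a height~1 condition $\Sigma$ on every finite subset of $B$, then it satisfies $\Sigma$.
\end{lemma}

\begin{proof}
Write $B$ as the union of finite sets $F_1\subseteq F_2\subseteq\cdots$. Take a family of polymorphisms that satisfies $\Sigma$ on $F_n$, restrict its members to arguments from $F_n$, and call the result an \emph{$n$-solution}. The group $\Aut(\bB)$ acts on the $n$-solutions by composition from the outside, with finitely many orbits. By K\H{o}nig's lemma we can choose one orbit for each $n$, compatibly with restriction. Applying automorphisms, we can then choose representatives that extend one another. Their union is a family of polymorphisms satisfying $\Sigma$.
\end{proof}

An $\omega$-categorical structure $\cC$ is a \emph{model-complete core} if each endomorphism of $\cC$ maps each finite tuple into its own $\Aut(\cC)$-orbit. Every $\omega$-categorical structure is homomorphically equivalent to an $\omega$-categorical model-complete core, which is unique up to isomorphism \cite{Bod07}. A $6$-ary $s\in\Pol(\cC)$ is a \emph{pseudo-Siggers polymorphism} if
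\[
  e_1(s(x,y,x,z,y,z))=e_2(s(y,x,z,x,z,y))\qquad\text{for all }x,y,z\in C
\]
holds for some endomorphisms $e_1,e_2$ of $\cC$.

\begin{theorem}[\cite{BP20}, with \cite{BOP18}]\label{thm:bp}
Let $\cC$ be an $\omega$-categorical model-complete core. If $\Pol(\cC)$ has no uniformly continuous minion homomorphism to $\Proj$, then $\cC$ has a pseudo-Siggers polymorphism.
\end{theorem}

\section{Siggers-like conditions induced by sums}\label{sec:lambda}

We now define the conditions $\Lambda_k$. Ternary operations are indexed by the group $\Zt=\{0,1,2\}$. Write $p_i$ for the $i$-th coordinate map on a power of $\Zt$, or on a subset of such a power, and let $\sigma:=p_1+\dots+p_k\colon\Zt^k\to\Zt$. Put
\[
  H_k:=\{a\in\Zt^k\mid\sigma(a)=0\},\qquad
  E:=\{(a_1,a_2)\in\Zt^2\mid a_1\neq a_2\}.
\]
We list $E$ as $(0,1),(1,0),(0,2),(2,0),(1,2),(2,1)$. Then $6$-ary operations become $E$-ary ones, and the two sides of the Siggers identity are $s^{p_1}$ and $s^{p_2}$.

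\begin{definition}\label{def:lambda}
Let $k\geq3$. The condition $\Lambda_k$ has an $E$-ary symbol $s$, two $H_k$-ary symbols $u_1,u_2$, and two $\Zt^k$-ary symbols $v_1,v_2$. For $j\in\{1,2\}$, it contains the identities
\begin{align*}
  u_j^{p_i}&\approx v_j^{p_i}\qquad(1\leq i\leq k),\\
  v_j^{\sigma}&\approx s^{p_j}.
\end{align*}
\end{definition}

Informally, $u_j$ and $v_j$ certify that the $j$-th side of the Siggers identity takes the value $0$, while $s$ certifies that the two sides take different values.

\begin{lemma}\label{lem:basic}
The condition $\Lambda_k$ is non-trivial, and it implies $\Lambda_{k+1}$.
\end{lemma}

\begin{proof}
Suppose that projections $s=\pr_e$, $u_j=\pr_{a_j}$, and $v_j=\pr_{b_j}$ satisfy $\Lambda_k$. The first line of identities gives $b_j=a_j\in H_k$. The second then gives $p_j(e)=\sigma(b_j)=0$ for both $j$, which contradicts $e\in E$.

Now let $s,u_j,v_j$ satisfy $\Lambda_k$ in some clone. The map $\iota\colon a\mapsto(a,0)$ sends $\Zt^k$ to $\Zt^{k+1}$ and $H_k$ to $H_{k+1}$, and it preserves the sum and the first $k$ coordinates. So $s,u_j^\iota,v_j^\iota$ satisfy all identities of $\Lambda_{k+1}$, except perhaps those for $i=k+1$. These say that $u_j(x,\dots,x)=v_j(x,\dots,x)$, which follows from $u_j^{p_1}=v_j^{p_1}$.
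\end{proof}

\section{There is a weakest height 1 condition for each arity}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. We isolate a configuration that is present whenever $\Lambda_k$ fails in spite of a pseudo-Siggers polymorphism, and then show that homogeneous structures of small arity do not contain it.

\subsection{Encoding sums}

\begin{definition}\label{def:encode}
A structure $\bB$ \emph{encodes $k$-fold sums} if there are $d\geq1$ and an $\Aut(\bB)$-invariant relation $R\subseteq(B^d)^k$ with the following property. For every $n\geq1$ there is a map $\tau\colon\Zt^n\to B^d$ such that, for all $w_1,\dots,w_k\in\Zt^n$,
\[
  (\tau(w_1),\dots,\tau(w_k))\in R\quad\Longleftrightarrow\quad w_1+\dots+w_k=0.
\]
\end{definition}

It is essential that $d$ and $R$ do not depend on $n$. The image of $\tau$ need not be definable. The notion is a finitary instance of local trace definability in the sense of Walsberg \cite{Wal26}.

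\begin{lemma}\label{lem:transfer}
Let $\bB$ be $\omega$-categorical.
\begin{enumerate}
\item If the model-complete core of $\bB$ encodes $k$-fold sums, then so does $\bB$.
\item If $\bB$ encodes $k$-fold sums and is first-order interpretable in $\aA$, then $\aA$ encodes $k$-fold sums.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\cC$ be the model-complete core, with homomorphisms $g\colon\cC\to\bB$ and $h\colon\bB\to\cC$. Let $R$ and the maps $\tau$ be an encoding in $\cC$. The relation
\[
  R':=\{\alpha(g(c))\mid \alpha\in\Aut(\bB),\ c\in R\}
\]
is $\Aut(\bB)$-invariant. We claim that $g(c)\in R'$ only if $c\in R$. Indeed, if $g(c)=\alpha(g(c'))$ with $c'\in R$, then $(h\circ g)(c)=(h\circ\alpha\circ g)(c')$. Both $h\circ g$ and $h\circ\alpha\circ g$ are endomorphisms of $\cC$, so $c$ and $c'$ lie in the same orbit, and $c\in R$. Thus $R'$ and the maps $g\circ\tau$ are an encoding in $\bB$.

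For (2), let $\theta\colon D\to B$ be the interpretation, where $D\subseteq A^m$, and let $R$ and the maps $\tau$ be an encoding in $\bB$. The preimage of $R$ under $\theta$ is an $\Aut(\aA)$-invariant subset of $(A^{md})^k$. It remains to replace each $\tau(w)$ by one of its preimages.
\end{proof}

\subsection{Iterating a pseudo-Siggers polymorphism}

For an $I$-ary operation $f$ and a $J$-ary operation $g$ on the same set, let $g*f$ be the $(I\times J)$-ary operation
\[
  (g*f)(x):=g\Bigl(\bigl(f(x(\cdot,j))\bigr)_{j\in J}\Bigr).
\]
So $g$ is the outer operation, and it is applied to copies of $f$ on disjoint sets of variables. For maps $\pi,\rho$ defined on $I$ and $J$, respectively, and for unary $e$, the definition gives
\begin{equation}\label{eq:star}
  (g*f)^{\pi\times\rho}=g^\rho*f^\pi,\qquad (e\circ g)*f=e\circ(g*f).
\end{equation}

Let $\cC$ be a structure with a pseudo-Siggers polymorphism $s$, say $e_1\circ s^{p_1}=e_2\circ s^{p_2}$, and put $t:=s^{p_1}$. We define $\Zt^n$-ary polymorphisms $t_n$ by
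\[
  t_0:=\id,\qquad t_n:=t*t_{n-1},
\]
where $\Zt^0$ is a one-element set and $\Zt^n=\Zt^{n-1}\times\Zt$. For $w\in\Zt^n$, let $\lambda_w\colon\Zt^n\to\Zt$ be the linear form $a\mapsto\sum_{l=1}^n w(l)a(l)$, and define the ternary polymorphism
\[
  f_w:=t_n^{\lambda_w}.
\]
The next lemma says that for $w\neq0$, the operation $f_w$ is again one side of a pseudo-Siggers identity, up to an endomorphism. This holds no matter how large $n$ is.

\begin{lemma}\label{lem:forms}
For every non-zero $w\in\Zt^n$ there are an $E$-ary $g\in\Pol(\cC)$ and an endomorphism $e$ of $\cC$ such that
\[
  f_w=e\circ g^{p_1}\qquad\text{and}\qquad e_1\circ g^{p_1}=e_2\circ g^{p_2}.
\]
\end{lemma}

\begin{proof}
We use induction on $n$; for $n=0$ there is nothing to prove. Write $w=(w',c)$ with $c\in\Zt$, and define $\mu\colon\Zt\times\Zt\to\Zt$ by $\mu(b,a):=b+ca$. Then $\lambda_w=\mu\circ(\lambda_{w'}\times\id)$, so \eqref{eq:star} yields
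\[
  f_w=(t*f_{w'})^{\mu}.
\]

If $c=0$, this reads $f_w(x)=t(f_{w'}(x),f_{w'}(x),f_{w'}(x))$. As $y\mapsto t(y,y,y)$ is an endomorphism and $w'\neq0$, the induction hypothesis finishes this case.

If $c\neq0$, then
\[
  \rho\bigl(b,(a_1,a_2)\bigr):=(b+ca_1,\,b+ca_2)
\]
defines a map $\rho\colon\Zt\times E\to E$. Let $g:=(s*f_{w'})^\rho$. For $j\in\{1,2\}$ we have $p_j\circ\rho=\mu\circ(\id\times p_j)$, and therefore
\[
  g^{p_j}=(s^{p_j}*f_{w'})^{\mu}.
\]
For $j=1$ this is $f_w$, so we may take $e=\id$. Moreover, $e_1\circ g^{p_1}=e_2\circ g^{p_2}$ follows from $e_1\circ s^{p_1}=e_2\circ s^{p_2}$ and the second rule in \eqref{eq:star}.
\end{proof}

\begin{proposition}\label{prop:encode}
Let $\cC$ be an $\omega$-categorical model-complete core with a pseudo-Siggers polymorphism, and let $k\geq3$. If $\Pol(\cC)$ does not satisfy $\Lambda_k$, then $\cC$ encodes $k$-fold sums.
\end{proposition}

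\begin{proof}
By Lemma~\ref{lem:compact}, there is a finite non-empty $F\subseteq C$ on which $\Pol(\cC)$ does not satisfy $\Lambda_k$. Let $d:=|F|^3$. For a ternary operation $f$, write $[f]\in C^d$ for the tuple of its values on $F^3$, in some fixed order. Define
\begin{align*}
  R&:=\bigl\{([u^{p_1}],\dots,[u^{p_k}])\bigm| u\in\Pol(\cC)\text{ is $H_k$-ary}\bigr\},\\
  Z&:=\bigl\{[v^\sigma]\bigm| v\in\Pol(\cC)\text{ is $\Zt^k$-ary and }([v^{p_1}],\dots,[v^{p_k}])\in R\bigr\}.
\end{align*}
Both sets are $\Aut(\cC)$-invariant, since $u$ and $v$ can be composed with an automorphism from the outside. The choice of $F$ means that
\begin{equation}\label{eq:fail}
  \text{no $E$-ary $g\in\Pol(\cC)$ has both $[g^{p_1}]\in Z$ and $[g^{p_2}]\in Z$.}
\end{equation}
Indeed, such a $g$, together with the witnesses for these two memberships, would satisfy $\Lambda_k$ on $F$.

Fix $n\geq1$ and set $\tau(w):=[f_w]$ for $w\in\Zt^n$. We first show that
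\begin{equation}\label{eq:nonzero}
  \tau(w)\notin Z\qquad\text{for all }w\neq0.
\end{equation}
Take $g$ as in Lemma~\ref{lem:forms}. Since $\cC$ is a model-complete core, the tuples $[f_w]$, $[g^{p_1}]$, and $[g^{p_2}]$ lie in one orbit. If the first were in $Z$, then all three would be, contrary to \eqref{eq:fail}.

Now let $w_1,\dots,w_k\in\Zt^n$ and $w:=w_1+\dots+w_k$. Consider the map $\lambda:=(\lambda_{w_1},\dots,\lambda_{w_k})\colon\Zt^n\to\Zt^k$, which satisfies $p_i\circ\lambda=\lambda_{w_i}$ and $\sigma\circ\lambda=\lambda_w$.

If $w=0$, then we can regard $\lambda$ as a map into $H_k$. The $H_k$-ary polymorphism $u:=t_n^\lambda$ has $u^{p_i}=f_{w_i}$ for all $i$, so $(\tau(w_1),\dots,\tau(w_k))\in R$.

Conversely, suppose that $(\tau(w_1),\dots,\tau(w_k))\in R$. The $\Zt^k$-ary polymorphism $v:=t_n^\lambda$ has $v^{p_i}=f_{w_i}$ and $v^\sigma=f_w$. Hence $\tau(w)\in Z$, and \eqref{eq:nonzero} gives $w=0$.
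\end{proof}

\subsection{Homogeneous structures do not encode long sums}

\begin{theorem}[Hales--Jewett \cite{HJ63}]\label{thm:hj}
For every finite set $H$ and every $q\geq1$ there is $n\geq1$ with the following property. For each coloring of $H^n$ with $q$ colors, there is a word $L$ of length $n$ over $H\cup\{\star\}$, containing the new symbol $\star$ at least once, such that the words $L(z)$ for $z\in H$ all have the same color. Here $L(z)$ arises from $L$ by replacing every $\star$ with $z$.
\end{theorem}

The following lemma is a version of the argument in \cite{Mac91,Wal26}. We give the proof because we need the exact bound on the arity.

\begin{lemma}\label{lem:macpherson}
Let $k\geq3$, and let $\aA$ be a homogeneous structure with finitely many relations, all of arity less than $k$. Then $\aA$ does not encode $k$-fold sums.
\end{lemma}

\begin{proof}
Suppose that $d$ and $R$ are as in Definition~\ref{def:encode}. Let $q$ be the number of orbits of $\Aut(\aA)$ on $A^{dk}$. Choose $n$ by Theorem~\ref{thm:hj} for $H_k$ and $q$, and let $\tau\colon\Zt^n\to A^d$ be the corresponding map.

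View a word $W$ of length $n$ over $\Zt^k$ as a matrix whose columns are the letters of $W$. If its rows are $w_1,\dots,w_k\in\Zt^n$, put
\[
  T(W):=(\tau(w_1),\dots,\tau(w_k)).
\]
This tuple consists of $k$ blocks of length $d$. It lies in $R$ if and only if all letters of $W$ lie in $H_k$. Color each $W\in(H_k)^n$ by the orbit of $T(W)$, and take $L$ as in Theorem~\ref{thm:hj}.

We may substitute into $L$ any letter from $\Zt^k$. Let $z:=(1,0,\dots,0)$, which is not in $H_k$. Since $\star$ occurs in $L$, we have
\[
  T(L(z))\notin R,\qquad T(L(0))\in R.
\]
We show that these two tuples satisfy the same atomic formulas. An atomic formula has fewer than $k$ variables; for equalities this uses $k\geq3$. So it involves no entry of the $i$-th block, for some $i$. Let $z'\in H_k$ be obtained from $z$ by subtracting $1$ in the $i$-th coordinate. The matrices $L(z)$ and $L(z')$ differ only in row $i$, so the formula has the same truth value on $T(L(z))$ and $T(L(z'))$. By the choice of $L$, the tuples $T(L(z'))$ and $T(L(0))$ lie in the same orbit, so the truth value on $T(L(0))$ is also the same.

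By homogeneity, $T(L(z))$ and $T(L(0))$ lie in the same orbit. This contradicts the invariance of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The structure $\bB$ is $\omega$-categorical; let $\cC$ be its model-complete core. Item (3) implies (2) because $\Lambda_k$ is non-trivial (Lemma~\ref{lem:basic}), and (2) trivially implies (1). If (1) holds, then it also holds for $\cC$, and Theorem~\ref{thm:bp} gives (4).

Finally, assume (4). By Lemma~\ref{lem:macpherson}, $\aA$ does not encode $k$-fold sums. By Lemma~\ref{lem:transfer}, neither does $\bB$, and neither does $\cC$. Proposition~\ref{prop:encode} now shows that $\Pol(\cC)$ satisfies $\Lambda_k$. Since $\bB$ and $\cC$ are homomorphically equivalent, (3) follows.
\end{proof}

\begin{remark}
In contrast to the result of \cite{KP26} on clone homomorphisms, one cannot ask that \emph{every} minion homomorphism to $\Proj$ be uniformly continuous. Let $\bB$ be the homogeneous graph consisting of disjoint triangles $T_1,T_2,\dots$. On arguments from $T_i$, a polymorphism depends on exactly one coordinate, and these coordinates can be prescribed independently for different $i$. Taking their limit along a non-principal ultrafilter gives a minion homomorphism to $\Proj$ that is not uniformly continuous.
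\end{remark}

Homogeneity was used only in Lemma~\ref{lem:macpherson}. Theorem~\ref{thm:bp}, Proposition~\ref{prop:encode}, and Lemma~\ref{lem:transfer} therefore identify a feature shared by all $\omega$-categorical counterexamples, including those of \cite{BMOOPW19,GJKMP22}.

\begin{corollary}
Let $\bB$ be $\omega$-categorical. If $\Pol(\bB)$ has a minion homomorphism to $\Proj$ but no uniformly continuous one, then $\bB$ encodes $k$-fold sums for every $k\geq3$.
\end{corollary}

The structures in Theorem~\ref{thm:main} have at most $2^{p(n)}$ orbits of $n$-tuples for some polynomial $p$. We do not know whether such a bound alone suffices. Our proof does not decide this, since an infinite vector space over $\Zt$ obeys such a bound and does encode sums.

\begin{question}
Are items (1) and (2) of Theorem~\ref{thm:main} equivalent for every $\omega$-categorical $\bB$ with at most $2^{p(n)}$ orbits of $n$-tuples, where $p$ is a polynomial?
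\end{question}

\section{The bound on the arity is optimal}\label{sec:sharp}

We now prove Theorem~\ref{thm:sharp}. As in \cite{BMOOPW19}, the template is universal for the structures that omit homomorphic images of one finite structure. We construct a homogeneous expansion directly in order to control its arity. Fix $k\geq3$.

\begin{construction}
Take a $k$-ary symbol $\Sum$, a ternary symbol $\Diff$, binary symbols $\Edge$ and $\Apart$, and a unary symbol $\Zero$. Consider the universal closures of the following formulas, where $\overline y$ is a tuple of $k-1$ variables:
\begin{gather}
  \neg\bigl(\Sum(\overline y,z)\wedge\Sum(\overline y,z')\wedge\Apart(z,z')\bigr),\tag{A1}\\
  \Diff(z,z',x)\rightarrow\bigl(\Apart(z,z')\vee\Zero(x)\bigr),\tag{A2}\\
  \neg\bigl(\Edge(x,x')\wedge\Zero(x)\wedge\Zero(x')\bigr).\tag{A3}
\end{gather}
In a violation of one of these axioms, any two distinct elements involved occur together in a tuple of some relation. Hence a violation in a free amalgam lies within one of the two factors, and the finite models are closed under free amalgamation. Let $\aA_k$ be their Fra\"iss\'e limit. It is homogeneous and finitely bounded, its relations have arity at most $k$, and every countable model of the axioms embeds into it. Let $\bB_k$ be the reduct of $\aA_k$ to $\Sum$, $\Diff$, and $\Edge$.
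\end{construction}

Let $\oO_k$ be the structure with distinct elements $x_j,z_j,z_j'$ and the $k-1$ entries of $\overline y_j$, for $j\in\{1,2\}$, whose relations consist of the seven tuples
\[
  \Sum(\overline y_j,z_j),\quad\Sum(\overline y_j,z'_j),\quad\Diff(z_j,z'_j,x_j)\quad(j\in\{1,2\}),\qquad\Edge(x_1,x_2).
\]

\begin{lemma}\label{lem:dual}
A countable structure $\xX$ in the signature of $\bB_k$ has a homomorphism to $\bB_k$ if and only if $\oO_k$ has no homomorphism to $\xX$. In particular, $\oO_k$ has no homomorphism to $\bB_k$.
\end{lemma}

\begin{proof}
In a homomorphic image of $\oO_k$ in $\bB_k$, the pair $(z_j,z_j')$ is not in $\Apart$ by (A1). So $\Zero(x_j)$ holds for both $j$ by (A2), which contradicts (A3). This proves the last statement and the forward implication.

For the converse, we expand $\xX$. Let $\Apart(z,z')$ hold if there is no $\overline y$ with $\Sum(\overline y,z)$ and $\Sum(\overline y,z')$. Let $\Zero(x)$ hold if $\Diff(z,z',x)$ holds for some pair $(z,z')$ outside $\Apart$. Then (A1) and (A2) are true, and a violation of (A3) would give a homomorphism from $\oO_k$ to $\xX$. So the expansion embeds into $\aA_k$.
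\end{proof}

\begin{lemma}\label{lem:fails}
$\Pol(\bB_k)$ does not satisfy $\Lambda_k$.
\end{lemma}

\begin{proof}
On $\Zt$, interpret $\Sum$ as $H_k$, $\Edge$ as $E$, and $\Diff(z,z',x)$ as $z-z'=x$. A homomorphism from $\oO_k$ to this structure would identify $z_j$ with $z_j'$, and so send both $x_1$ and $x_2$ to $0$, which is impossible. By Lemma~\ref{lem:dual} there is a homomorphism $c$ from this structure to $\bB_k$. We use $c$ as an argument for ternary operations.

Let $f\in\Pol(\bB_k)$ be $I$-ary, and let $\varphi_1,\dots,\varphi_m\colon I\to\Zt$ satisfy one of the three relations pointwise. Then $(f^{\varphi_1}(c),\dots,f^{\varphi_m}(c))$ lies in the corresponding relation of $\bB_k$, since $f^{\varphi_i}(c)=f(c\circ\varphi_i)$.

Suppose that $s,u_j,v_j\in\Pol(\bB_k)$ satisfy $\Lambda_k$, and put
\[
  (\overline y_j,z_j):=\bigl(v_j^{p_1}(c),\dots,v_j^{p_k}(c)\bigr),\qquad
  z'_j:=v_j^{p_k-\sigma}(c),\qquad x_j:=v_j^\sigma(c).
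\]
The observation applied to $v_j$ gives $\Sum(\overline y_j,z_j')$ and $\Diff(z_j,z_j',x_j)$. Applied to $u_j$ it gives $\Sum(\overline y_j,z_j)$, because $u_j^{p_i}=v_j^{p_i}$. Applied to $s$ it gives $\Edge(x_1,x_2)$, because $s^{p_j}=v_j^\sigma$. So $\oO_k$ maps homomorphically to $\bB_k$, contrary to Lemma~\ref{lem:dual}.
\end{proof}

A \emph{quasi near unanimity operation} is an operation $f$ of arity at least $3$ such that $f(b)=f(a,\dots,a)$ whenever all but at most one of the entries of $b$ equal $a$. This is a non-trivial height~1 condition. The proof of the next lemma follows the corresponding argument for graphs in \cite[Section~5]{BMOOPW19}.

\begin{lemma}\label{lem:qnu}
$\bB_k$ has a quasi near unanimity polymorphism of arity $n:=7k+1$.
\end{lemma}

\begin{proof}
In the power $(\bB_k)^n$, identify each constant tuple with all tuples that differ from it in one entry. Let $\xX$ be the quotient, whose relations are the images of those of $(\bB_k)^n$. It suffices to find a homomorphism from $\xX$ to $\bB_k$. By Lemma~\ref{lem:dual}, we only have to exclude a homomorphism from $\oO_k$ to $\xX$.

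Suppose there is one. Represent each class by its constant tuple if it has one, and by its only member otherwise. Every member of a class differs from the representative in at most one coordinate. Each of the seven tuples of $\oO_k$ has at most $k$ entries, so the representatives of their images satisfy the required relation in all but at most $k$ coordinates. As $n>7k$, there is a coordinate in which all seven relations hold. This coordinate gives a homomorphism from $\oO_k$ to $\bB_k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Lemma~\ref{lem:dual}, $\CSP(\bB_k)$ is first-order definable. By Lemma~\ref{lem:qnu}, $\Pol(\bB_k)$ has no minion homomorphism to $\Proj$. The relations of $\aA_k$ have arity less than $k+1$, so $\Pol(\bB_k)$ satisfies $\Lambda_{k+1}$ by Theorem~\ref{thm:main}. It does not satisfy $\Lambda_k$ by Lemma~\ref{lem:fails}. Together with Lemma~\ref{lem:basic}, this shows that the chain decreases strictly.
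\end{proof}

\section{Topology is relevant for other targets}\label{sec:rationals}

The clone $\Mon$ consists of the monotone Boolean operations that fix $0$ and $1$. The polymorphisms of $(\Q,<)$ are the operations $f$ with $f(a)<f(b)$ whenever $a<b$ holds in every coordinate. The two lemmas below together prove Theorem~\ref{thm:rationals}. The second uses the identities of Hagemann and Mitschke \cite{HM73}; it is elementary, and we make no claim of novelty for it on its own.

\begin{lemma}
There is a minion homomorphism $\xi\colon\Pol(\Q,<)\to\Mon$.
\end{lemma}

\begin{proof}
Write $\mathbf 0$ and $\mathbf 1$ for the constant tuples. For an $I$-ary polymorphism $f$ and $a\in\{0,1\}^I$, let
\[
  f_-(a):=\sup\{f(a-\varepsilon\mathbf 1)\mid\varepsilon\in\Q,\ \varepsilon>0\}.
\]
This is a real number, and $f_-(a)\leq f(a)$. If $a\leq b$ in every coordinate, then $f(a-\varepsilon\mathbf 1)<f(b-\frac\varepsilon2\mathbf 1)$ for all $\varepsilon>0$, so $f_-(a)\leq f_-(b)$. Moreover,
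\[
  f_-(\mathbf 0)\leq f(\mathbf 0)<f(\tfrac12\mathbf 1)\leq f_-(\mathbf 1).
\]
Define $\xi(f)(a):=1$ if $f_-(a)>f_-(\mathbf 0)$, and $\xi(f)(a):=0$ otherwise. The inequalities above show that $\xi(f)\in\Mon$. Finally, $(f^\pi)_-(a)=f_-(a\circ\pi)$ for all $a$, including $a=\mathbf 0$, and hence $\xi(f^\pi)=\xi(f)^\pi$.
\end{proof}

\begin{lemma}
No minion homomorphism $\eta\colon\Pol(\Q,<)\to\Mon$ is uniformly continuous.
\end{lemma}

\begin{proof}
Suppose that for binary $f$, the value $\eta(f)$ depends only on the restriction of $f$ to $F^2$, where $F\subseteq\Q$ is finite and $|F|\geq2$. Let $\delta$ and $\Delta$ be the smallest and the largest distance between distinct points of $F$, and choose an integer $m>\Delta/\delta$. For $1\leq i\leq m$, put
\[
  \ell_i(x,y,z):=\Bigl(1-\frac{i-1}m\Bigr)x-\frac1m\,y+\frac im\,z.
\]
If $a,b\in F^3$ and $a<b$ in every coordinate, then $\ell_i(b)-\ell_i(a)\geq\delta-\Delta/m>0$. So the restriction of $\ell_i$ to $F^3$ is a partial homomorphism from $(\Q,<)^3$ to $(\Q,<)$. The former is a strict partial order and the latter is dense without endpoints. We can therefore extend this restriction, one point at a time, to a polymorphism $q_i$. For all $x,y\in F$ we have
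\[
  x=q_1(x,y,y),\qquad q_i(x,x,y)=q_{i+1}(x,y,y)\quad(1\leq i<m),\qquad q_m(x,x,y)=y.
\]

The only unary member of $\Mon$ is the identity, and projections are minors of the identity. So $\eta$ sends each projection to the corresponding projection. By the choice of $F$, the operations $r_i:=\eta(q_i)$ satisfy the displayed identities on $\{0,1\}$. They are monotone, so
\[
  1=r_1(1,0,0)\leq r_1(1,1,0)=r_2(1,0,0)\leq\dots\leq r_m(1,1,0)=0,
\]
a contradiction.
\end{proof}

\end{document}
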